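# Scaling limits of non-bipartite planar maps and of critical percolation clusters on random triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that non-bipartite critical Boltzmann planar maps with face degrees in the domain of attraction of an α-stable law converge to the stable gasket or carpet when α∈(1,2), and to the Brownian sphere when α=2. In particular, large critical percolation clusters of random triangulations converge to the 7/6-stable gasket, as conjectured by Bernardi, Curien and Miermont. Critical Ising clusters converge to the 11/6-stable carpet. We also prove convergence to the Brownian sphere for non-bipartite maps with prescribed face degrees, under a second moment condition.

## 1. Introduction

### 1.1 Previous results

Le Gall [LG] and Miermont [Mi2] proved that random quadrangulations converge to the Brownian sphere $\mathcal S_2$. Much more is known for *bipartite* maps, whose faces all have even degree. Marzouk obtained the Brownian sphere for prescribed face degrees [Ma1, Ma3] and for Boltzmann weights in the Gaussian domain of attraction [Ma2]. Building on [LGM], Curien, Miermont and Riera [CMR] proved that bipartite Boltzmann maps with large faces converge to a space $\mathcal S_\alpha$ of Hausdorff dimension $2\alpha$. It is called the stable gasket for $\alpha\in(1,3/2)$ and the stable carpet for $\alpha\in[3/2,2)$.

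For non-bipartite maps, the most general result I know of is due to Addario-Berry and Albenque [AA]. It covers *regular critical* Boltzmann weights, for which face degrees have exponential moments. This leaves three problems.

1. The extension of the stable limit to non-bipartite maps and to regularly varying tails, predicted after Theorem 1.1 of [CMR].
2. The conjecture of Bernardi, Curien and Miermont [BCM, §5.4] that critical percolation clusters of random triangulations, which are not bipartite, converge to $\mathcal S_{7/6}$.
3. The scaling limit of non-bipartite maps with prescribed face degrees, raised in [Ma1, §1] and [CKM, §7.2].

We solve the first two. We solve the third under a second moment condition like that of [Ma1], when odd faces have positive density.

### 1.2 New results

Maps are planar and rooted. We write $A^{-1}M$ for the vertex set of $M$ with its uniform probability measure and with graph distance divided by $A$. Convergence of such spaces is in distribution, for the Gromov–Hausdorff–Prokhorov topology.

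Given nonnegative weights $\mathbf q=(q_k)_{k\ge1}$, put $w(\mathfrak m)=\prod_f q_{\deg f}$, the product being over faces. We assume that $\mathbf q$ is *admissible*, meaning $\sum_{\mathfrak m} w(\mathfrak m)|V(\mathfrak m)|<\infty$. It is *critical* if $\sum w(\mathfrak m)|V(\mathfrak m)|^2=\infty$. Let

$$R_t=t+\sum w(\mathfrak m)\,t^{|V(\mathfrak m)|-1},\qquad R=R_1,\qquad B_n=\frac{R}{R-R_{1-1/n}} .$$

The sum runs over maps with a marked vertex $v_*$ whose root edge goes one step closer to $v_*$.

**Theorem 1.** *Suppose that $q_k>0$ for some odd $k$, and that for some $\alpha\in(1,2]$,*

$$w(|V|>n)\ \text{ is regularly varying with index }-1-1/\alpha. \tag{H}$$

*Let $M_n$ have law proportional to $w$ on maps with $n+1$ vertices, for those $n$ for which this is defined. Then*

$$B_n^{-1/2}M_n\to\mathcal S_\alpha\quad(\alpha<2),\qquad\quad (\sqrt2B_n/3)^{-1/2}M_n\to\mathcal S_2\quad(\alpha=2).$$

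Condition (H) holds exactly when $\mathbf q$ is critical and the degree of a typical face is in the domain of attraction of an α-stable law (Lemma 8). Theorem 1 is new even for finite variance, outside the regular critical case.

**Corollary 2.** *In each model below, let $\mathfrak C_n$ be the cluster of the root, conditioned to have $n$ vertices and equipped with its own graph distance. There is a model-dependent constant $C>0$ such that the following holds.*

1. *For site percolation at $p=1/2$, and bond percolation at $p=(2\sqrt3-1)/11$, on the critical Boltzmann triangulation [BCM], we have $Cn^{-3/7}\mathfrak C_n\to\mathcal S_{7/6}$.*
2. *For the Ising Boltzmann triangulation of [AM], with weight $g$ per monochromatic edge and $g_c=1+1/\sqrt7$:*
   - *$Cn^{-3/7}\mathfrak C_n\to\mathcal S_{7/6}$ if $0<g<g_c$;*
   - *$Cn^{-3/11}\mathfrak C_n\to\mathcal S_{11/6}$ if $g=g_c$;*
   - *$Cn^{-1/4}\mathfrak C_n\to\mathcal S_2$ if $g>g_c$.*

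**Theorem 3.** *Let $M_n$ be uniform among maps with $n$ faces, of which $n_k=n_k(n)$ have degree $k$, where $\sum kn_k$ is even. Suppose that $n_k/n\to p_k$ for every $k$, and that*

$$\frac1n\sum k^2n_k\to\sum k^2p_k<\infty,\qquad \sum kp_k>2,\qquad \sum_{k\text{ odd}}p_k>0 .$$

*Then $(9/(\gamma n))^{1/4}M_n\to\mathcal S_2$, where $\gamma$ is given explicitly by (13).*

### 1.3 Method

Delete the edges whose endpoints are at the same distance from a marked vertex. What remains is a bipartite map, coded by a one-type tree whose leaves are the unmarked vertices. The labels around a merged face are no longer uniform. However, they are exactly centred, they obey moment bounds that do not depend on $\mathbf q$, and they carry asymptotically half of the bipartite variance.

Fixing the number of vertices thus becomes conditioning a Galton–Watson tree on its number of leaves. We use Kortchemski's method for this conditioning [K]: stop an i.i.d. sequence at its $n$-th leaf, apply the cyclic lemma, and remove the conditioning on each half by a local limit theorem. Applied to nodes that carry whole merged faces, it transfers our estimates to the conditioned map.

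We borrow several other ideas. Contracting a multitype tree to one type appears in [Mi1]. Controlling labels by the Łukasiewicz path and by a spinal decomposition follows [BM, Ma1, Ma3]. The truncation to large faces follows [LGM]. The limit metric is identified by Le Gall's re-rooting argument [LG], as suggested in [CMR].

### 1.4 The limit spaces

For $\alpha=2$, let $X$ be the standard Brownian excursion. Given $X$, let $Z$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}X$.

For $\alpha<2$, let $X$ be the normalized excursion of the spectrally positive Lévy process with Laplace exponent $\lambda^\alpha$, and write $\Delta_s$ for its jumps. Set $x_{s,t}=(\inf_{[s,t]}X-X_{s-})_+$. Let $Z$ be the continuous version of

$$Z_t=\sum_{s\le t,\ \Delta_s>0}\Delta_s^{1/2}\,\mathbf b_s(x_{s,t}/\Delta_s),$$

where the $\mathbf b_s$ are independent standard Brownian bridges.

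In both cases, for $s<t$ write $s\sim t$ if $X_{s-}=X_t=\inf_{[s,t]}X$, and put

$$D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big).$$

Let $D^*$ be the largest pseudometric that is bounded by $D^\circ$ and vanishes on pairs $s\sim t$. Then $\mathcal S_\alpha$ is $[0,1]/\{D^*=0\}$ with the image of Lebesgue measure. We use three known facts.

- **(F1)** For independent uniform $U,U'$, the variable $D^*(U,U')$ has the law of $Z_U-\min Z$. Indeed, both are the limit of the distance between two uniform vertices in the bipartite models of [LG, CMR].
- **(F2)** Almost surely, the local minima of $X$ in $(0,1)$ occur at continuity points and have distinct values, none equal to $X_{s-}$ for a jump time $s$. This is a standard consequence of the Markov property.
- **(F3)** If $\alpha<2$, then $X_t=\sum_{s\le t}x_{s,t}$ [CK, §3].

Below, $C$ denotes a constant that may change from line to line.

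## 2. The encoding

### 2.1 Merged faces

Label the vertices of a map by their distance to a marked vertex $v_*$. Call an edge *level* if its endpoints have the same label. Deleting all level edges leaves a connected bipartite map with the same labels. Conversely, one may add non-crossing chords between equally labelled corners in any face of a pointed bipartite map without changing the labels.

A *dissection* is a $2m$-gon with non-crossing chords, where loops and multiple chords are allowed. Its inner regions, called *cells*, are faces of the original map. They form a tree, with one edge for each chord. The word *side* will always mean one of the $2m$ boundary edges.

Going round the polygon, each side carries a label increment $\pm1$. By induction on the tree of cells, all chords join equal labels if and only if **the signs in each cell sum to zero**. We call such signs *balanced*. Sides with sign $-1$ are *down sides*. The *shape* of a dissection is its class under rotation, with signs forgotten.

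Given a shape, choose uniformly a balanced signed dissection of that shape, rooted at a down side. Number the down sides $0,\dots,m-1$ from the root. Let $\beta_i$ be the label at the start of down side $i$ minus the label at the start of the root, and put $\beta_m=0$. We call $\beta$ the *bridge* of the shape, and set

$$\mathsf v=\sum_{i=1}^m\mathbb E\beta_i^2 .$$

Let $0<\delta<1/3$. A cell $P$ is *δ-dominant* if every arc $I$ of sides satisfies $\big||I\cap P|-|I|/2\big|\le\delta m$. A shape with such a cell is *δ-regular*.

A δ-dominant cell has at least $(1-\delta)m$ sides, and each gap between its consecutive sides has length at most $2\delta m$. Any other cell has all its sides in one gap. Hence there is at most one δ-dominant cell.

**Lemma 4.**

*(i) For every shape, $\mathbb E\beta_i=0$. For $p\ge2$ and $0\le i\le j\le m$,*
$$\mathbb E|\beta_j-\beta_i|^p\le C_p\min(j-i,\ m-j+i)^{p/2},$$
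*where $C_p$ depends only on $p$. In particular $\mathsf v\le Cm(m-1)$.*

*(ii) Along δ-regular shapes with $m\to\infty$ and $\delta\to0$, the process $m^{-1/2}\beta_{\lfloor mt\rfloor}$ converges in law, for the uniform topology, to a standard Brownian bridge. Moreover $\mathsf v/m^2\to1/6$.*

*Proof.* (i) Moving the root to the next down side permutes the rooted signed dissections of the given shape. So the increments of $\beta$ are cyclically stationary. They sum to zero, hence are centred. By stationarity it suffices to prove $\mathbb E|\beta_i|^p\le C_pi^{p/2}$ for $1\le i<m$.

Fix a rooted dissection and give it uniform balanced signs. Different cells are independent, and the signs in one cell are drawn without replacement from a balanced urn. By Hoeffding's comparison theorem [H], the sum over any $j$ sides is at least $x$ with probability at most $e^{-x^2/2j}$, and likewise for the lower tail. Conditioning the root to be a down side costs a factor 2.

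Let $H_j$ be the sum of the first $j$ signs. Down side $i$ is preceded by exactly $2i+\beta_i$ sides. For an integer $x\ge1$, it follows that $\beta_i\ge x$ implies $H_{2i+x}\ge x$, and that $\beta_i\le-x$ implies $H_{2i-x+1}\le-x$. Therefore

$$\mathbb P(|\beta_i|\ge x)\le4\exp\Big(-\frac{x^2}{2(2i+x)}\Big),$$

which gives the moment bound.

(ii) Fix the rooted dissection. The subgaussian bound makes $m^{-1/2}H_{\lfloor 2mt\rfloor}$ tight, with continuous limits. Every complete gap of the dominant cell has sum zero. So the other cells contribute to $H_j$ only through at most two incomplete gaps, with second moment $O(\delta m)$.

The dominant cell contributes a simple random walk bridge of length $m+o(m)$, evaluated at time $j/2+o(m)$, with possibly its first step prescribed. Thus $m^{-1/2}H_{\lfloor 2mt\rfloor}$ converges to a standard Brownian bridge. Since $\beta_i=H_{2i+\beta_i}$ and $\max|\beta_i|=O_{\mathbb P}(\sqrt m)$, the same holds for $\beta$. By (i) and uniform integrability, $\mathsf v/m^2\to\int_0^1t(1-t)\,dt=1/6$. ∎

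### 2.2 Mobiles and trees

Suppose that the root edge goes one step closer to $v_*$. Let $N$ be the number of non-level edges and $\Lambda$ the number of level edges.

Apply the bijection of Bouttier, Di Francesco and Guitter [BDG] to the bipartite map. It gives a *mobile*: a plane tree with $N$ edges whose generations are alternately white and black. White vertices are the map vertices other than $v_*$. A black vertex $v$ of degree $m_v$ is a merged face with $2m_v$ sides. Its $c$-th child has the label of its parent plus $\beta^v_c$. Our pointed maps are therefore in bijection with mobiles in which each black vertex carries a balanced signed dissection rooted at a down side.

Let $u_0,\dots,u_N=u_0$ be the white vertices in contour order, and let $L_i$ be the label of $u_i$, shifted so that $L_0=0$. The standard distance estimates for this bijection give, for $i<j$,

$$\begin{aligned}
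d(v_*,u_i)&=L_i-\min L+1,\\
d(u_i,u_j)&\le L_i+L_j-2\max\Big(\min_{[i,j]}L,\min_{[0,i]\cup[j,N]}L\Big)+2 .
\end{aligned}\tag{1}$$

They remain true when the level edges are restored.

Put $\xi_i=m_v$ if the contour step from $u_i$ to $u_{i+1}$ visits a black vertex $v$ for the first time. Otherwise, and for $i=N$, put $\xi_i=0$. These are the offspring numbers, in depth-first order, of the Janson–Stefánsson tree $T$ [JS, Ma1]. We call its vertices *nodes*. Internal nodes are the black vertices. Leaves are the last visits to the white vertices.

Let $W_i=\sum_{j<i}(\xi_j-1)$ be the Łukasiewicz path of $T$. The *spine* of node $i$ is the list of pairs $(v,c)$, where $v$ is a strict ancestor in $T$ and $c$ is the rank of the child of $v$ leading to $i$. Then

$$W_i=\sum_{(v,c)}(m_v-c),\qquad L_i=\sum_{(v,c)}\beta^v_c. \tag{2}$$

Pairs with $c=m_v$ contribute zero. The other pairs describe the black ancestors of $u_i$ in the mobile. In particular,

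$$W_i=W_j=\min_{[i,j]}W\quad\Longrightarrow\quad u_i=u_j. \tag{3}$$

The face degrees of the map depend only on the shapes. Consequently, both of our models, restricted to such root edges, have the following property.

> **(U)** Given the multiset of nodes with their shapes, $T$ is a uniform plane tree on these nodes. Given $T$ and the shapes, the bridges are independent, with the laws defined in §2.1.

From now on, conditioning on $T$ includes its shapes. Write

$$\sigma^2=\sum_vm_v(m_v-1),\qquad \Delta=\max_v m_v,\qquad \mathcal V=\sum_v\mathsf v(v).$$

## 3. A convergence criterion

**Proposition 5.** *Let $M_n$ be random maps, each with a uniformly chosen marked vertex. Suppose that, as unrooted pointed maps, they are within $o(1)$ in total variation of maps satisfying (U). Suppose that $N\to\infty$ in probability, and that with high probability $T$ has at least $c_0N$ leaves, for a fixed $c_0>0$. Let $B_n\to\infty$.*

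*(a) If $\sigma^2/B_n^2\to2$, $\Delta/\sigma\to0$ and $\mathcal V/\sigma^2\to1/6$ in probability, then $(\sqrt2B_n/3)^{-1/2}M_n\to\mathcal S_2$.*

*(b) Let $\alpha<2$. Suppose that $\sigma/B_n$ is tight and that $W_{\lfloor Nt\rfloor}/B_n\to X$ in law for the Skorokhod topology. Suppose also that for all $\varepsilon>0$ and $\delta\in(0,1/3)$, with high probability every node with $m_v>\varepsilon B_n$ is δ-regular. Then $B_n^{-1/2}M_n\to\mathcal S_\alpha$.*

*Proof.* Condition on the nodes and regard them as distinguishable. By the cyclic lemma, their depth-first order is a cyclic shift of a uniform permutation. In particular, the empirical measure of the leaf times $i/N$ converges to Lebesgue measure. Also $\sigma^2+1=\sum(m_v-1)^2\ge c_0N$.

**Step 1: tightness of the labels.** Let $W^\circ$ be the walk with increments $m_v-1$ in uniform random order. These increments are at least $-1$, and $e^y\le1+y+y^2$ for $y\le1$. Hoeffding's comparison theorem therefore gives

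$$\mathbb E\,e^{\lambda(W^\circ_i-W^\circ_{i+h})}\le\exp(1+2\lambda^2\sigma^2h/N),\qquad0\le\lambda\le1 .$$

Since $\sigma^2/N$ is bounded below, it follows that $\mathbb E(W^\circ_i-W^\circ_{i+h})_+^8\le C\sigma^8(h/N)^4$.

Divide by $\sigma^8(h/N)^2$ and sum over all dyadic intervals. The sum is bounded. Every interval is a union of dyadic intervals, at most two of each length, and a cyclic shift cuts an interval into at most two pieces. Hence there is a random $K$ with $\mathbb EK^8\le C$ such that

$$W_i-W_j\le K\sigma\big((j-i)/N\big)^{1/4}\qquad\text{for all }i\le j. \tag{4}$$

The path $W'$ of the mirror image of the mobile has the same law as $W$. Enlarging $K$, we may assume (4) for $W'$ too. Note that $W'_{N-i}$ is the sum of the ranks $c$ over the black ancestors of $u_i$.

Fix $i<j$. If the last common ancestor of $u_i$ and $u_j$ in the mobile is white, call it $u$. If it is black, let $u$ be its child leading to $u_j$. In both cases $u=u_l$ for some $l\in[i,j]$.

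Given $T$, the difference $L_j-L_i$ is a sum of independent centred terms, one for each black vertex on the path from $u_i$ to $u_j$. By Lemma 4, the squares of their $L^{16}$ norms sum to at most

$$C\big[(W_i-W_l)+(W'_{N-j}-W'_{N-l})\big].$$

The Marcinkiewicz–Zygmund and Minkowski inequalities give

$$\mathbb E\big[|L_j-L_i|^{16}\mid T\big]\le C(K\sigma)^8\big((j-i)/N\big)^2 .$$

By Kolmogorov's criterion, the interpolated process $\sigma^{-1/2}L_{Nt}$ is tight.

**Step 2: the limit of the labels in case (a).** The invariance principle for exchangeable increments [Bi, Theorem 24.1], followed by Vervaat's transformation, gives $W_{\lfloor Nt\rfloor}/\sigma\to X$.

There are $N$ *slots* $(v,c)$ with $1\le c\le m_v$. Fix a leaf. There are $N!$ trees on the nodes. By the cyclic lemma for forests, the leaf has a given spine $((v_i,c_i))_{i\le h}$ with probability

$$\frac{(N-h-1)!}{N!}\sum_{i\le h}(m_{v_i}-1).$$

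So its spine can be sampled by listing the slots in uniform random order and stopping just before a node is repeated.

Suppose that $f$ is a function on slots with $|f(v,c)|\le C(m_v-c)$. Its mean square is at most $C\Delta\sigma^2/N$. Let $\Sigma_h$ be its centred partial sums along the list. Then $\Sigma_h/(N-h)$ is a martingale. For fixed $A$, Doob's inequality yields

$$\mathbb E\max_{h\le AN/\sigma}\Sigma_h^2\le CA\Delta\sigma=o(\sigma^2). \tag{5}$$

Here $N/\sigma\ge\sigma/\Delta\to\infty$, and $N/\sigma=o(N)$.

First take $f=m_v-c$, whose mean is $\sigma^2/2N$. By (2) and (5), a spine longer than $AN/\sigma$ forces $\max W\ge A\sigma/2-o_{\mathbb P}(\sigma)$. Since $\max W/\sigma$ is tight, the spine has length $O_{\mathbb P}(N/\sigma)$.

Next take $f=\mathbb E(\beta^v_c)^2-(2\mathcal V/\sigma^2)(m_v-c)$, which has mean zero. Then (5) shows that, uniformly over the leaf and its ancestors $v$,

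$$\operatorname{Var}(L(v)\mid T)=\tfrac13W(v)+o_{\mathbb P}(\sigma).$$

Now sample finitely many independent uniform leaves. Suppose that two of them occur at times $i\le j$ and have last common ancestor $v$ in $T$. Then

$$\operatorname{Cov}(L_i,L_j\mid T)=\operatorname{Var}(L(v)\mid T)+O(\Delta),\qquad \min_{[i,j]}W=W(v)+O(\Delta).$$

The fourth moments of the terms of $L_i$ in (2) sum to at most $C\Delta\max W=o_{\mathbb P}(\sigma^2)$. So Lyapunov's central limit theorem applies given $T$ and the sampled leaves. The sampled times are asymptotically uniform and independent of $W$. Together with Step 1, this proves

$$\big(W_{\lfloor Nt\rfloor}/\sigma,\ (\sigma/3)^{-1/2}L_{Nt}\big)\to(X,Z).$$

**Step 3: the limit of the labels in case (b).** By Skorokhod's representation, assume that $W_{\lfloor N\cdot\rfloor}/B_n\to X$ almost surely. Fix $t$ and an integer $J$. The $J$ largest nodes correspond to the $J$ largest jumps of $X$, at times $s_1,\dots,s_J$.

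A node $i<\lfloor Nt\rfloor$ contributes $(\min_{[i+1,\lfloor Nt\rfloor]}W-W_i)_+$ to the sum (2) for $W_{\lfloor Nt\rfloor}$. For the $j$-th largest node, this quantity divided by $B_n$ tends to $x_{s_j,t}$, interpreted as zero if $s_j>t$. By Lemma 4(ii), the contributions of these nodes to $B_n^{-1/2}L_{\lfloor Nt\rfloor}$ converge to the corresponding $J$ terms of $Z_t$. This holds jointly for finitely many $t$.

By Lemma 4(i), the limsup of the conditional variance of the remaining contribution is at most $C(X_t-\sum_{j\le J}x_{s_j,t})$. This tends to zero as $J\to\infty$, by (F3). With Step 1 we obtain

$$\big(W_{\lfloor Nt\rfloor}/B_n,\ B_n^{-1/2}L_{Nt}\big)\to(X,Z).$$

**Step 4: the metric.** Rescale distances by the same factor as labels. By (1) and the triangle inequality, the rescaled functions $d(u_{\lfloor Ns\rfloor},u_{\lfloor Nt\rfloor})$ are tight for uniform convergence, with continuous limits. Pass to a subsequence along which they converge, jointly with the coding functions, to a pseudometric $D$. We may assume that the convergence is almost sure. Then $D\le D^\circ$. Since the leaf times equidistribute, the maps converge to $[0,1]/\{D=0\}$ with the image of Lebesgue measure.

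We check that $s\sim t$ implies $D(s,t)=0$. This is clear for $(s,t)=(0,1)$. Otherwise, by (F2), after splitting the interval at most once we may assume that $X_{u-}>X_t$ for all $u\in(s,t)$.

- If $s$ is a jump time, let $i$ be the corresponding discrete jump and let $j$ be the first return of $W$ to $W_i$. By (F2), $(i/N,j/N)\to(s,t)$, and (3) applies.
- If not, take continuity points $s<s'<u<t$. Let $i$ minimize $W$ on $[Ns',Nu]$, and let $j$ be the first time from $Nu$ on with $W_j=W_i$. Again (3) applies. As $n\to\infty$ and then $s'\downarrow s$, all limit points of $(i/N,j/N)$ tend to $(s,t)$.

Thus $D\le D^*$.

Finally, the marked vertex of $M_n$ is uniform. So the distance between two independent uniform vertices has the same law as the distance from one uniform vertex to $v_*$. By (1), $D(U,U')$ has the law of $Z_U-\min Z$. By (F1) this is also the law of $D^*(U,U')$. As $D\le D^*$, the two variables agree almost surely, and continuity gives $D=D^*$. ∎

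## 4. One merged face under the Boltzmann law

In this section $\mathbf q$ is admissible, $q_k>0$ for some odd $k$, and $q_k>0$ for some $k\ge3$. By Euler's formula, the last condition follows from (H).

### 4.1 Words

A *word of degree $k$* is a sequence $x\in\{-1,0,1\}^{k-1}$ whose sum, called its *type*, is 0 or 1. Let $l(x)$ be its number of zeros and $d(x)$ its number of letters $+1$.

Take a balanced dissection rooted at a down side. Go round the root cell, omitting the root and writing 0 for each chord. This gives a word of type 1. Behind each zero lies a cell that gives a word of type 0 in the same way, and so on. This is a bijection with finite trees of words. A cell with word $x$ has $d(x)$ down sides. We call the part behind a zero a *branch*.

Let $F(u,y)$ and $G(u,y)$ be the sums of $q_ku^{d(x)}y^{l(x)}$ over words of type 1 and type 0, respectively. Let $S(u)$ be the generating function of branches, with weight $u$ per down side. The encoding gives the classical equations of [BDG]:

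$$S(u)=G(u,S(u)),\qquad R_t=t+F(R_t,S(R_t)).$$

Put $S=S(R)$ and $r=\sqrt R$. We have $S>0$ because an odd degree is allowed. We have $S<\infty$ because $R<\infty$ and a degree $k\ge3$ is allowed.

Set $\omega(x)=r^{\#\{i:x_i\ne0\}}S^{l(x)}$, and define

$$P_0(x)=q_k\omega(x)/S\quad\text{on type }0,\qquad P_1(x)=q_k\omega(x)/r\quad\text{on type }1.$$

These measures have masses $1$ and $1-1/R$.

Define a random *node* as follows. It is a leaf with probability $1/R$. Otherwise its root word is drawn according to $P_1$, and all further words are drawn independently from $P_0$. Branches are almost surely finite, since the finite ones have total probability $S(R)/S=1$. Let $\xi$ be the number of down sides of the node, and $Y$ that of a branch.

A signed dissection with $m$ down sides has probability equal to its weight times $R^{m-1}$. So the Galton–Watson tree built from these nodes gives each finite decorated tree a probability equal to its weight divided by $R$. These probabilities sum to one, and therefore $\mathbb E\xi\le1$.

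Let $\mathsf M_j(i)=[\zeta^i](r\zeta+S+r/\zeta)^j$, and put

$$a=\sum_kq_k(k-1)\mathsf M_{k-2}(0),\qquad b=\sum_kq_k(k-1)\mathsf M_{k-2}(1)>0.$$

We write $P(f)$ for the integral of $f$ against a measure $P$. Removing a marked letter from a word gives

$$P_0(l)=P_1(d)=a,\qquad P_0(d)=rb/S,\qquad P_1(l)=Sb/r .$$

Since $\mathbb E\xi=a+(Sb/r)\mathbb EY\le1$, the mean $\mathbb EY$ is finite. Then $\mathbb EY=rb/S+a\,\mathbb EY$ shows that $a<1$ and that $\mathbb E\xi=a+b^2/(1-a)$.

**Assume, until Lemma 8, that $\mathbb E\xi=1$.** Then $a+b=1$ and $y:=\mathbb EY=r/S$. A node has on average $P_1(l)/(1-a)=S/r$ cells of type 0, and hence as many chords. The expected number of its cells with word $x$ is therefore

$$\nu(x)=P_1(x)+\frac SrP_0(x)=\frac{q_k\,\omega(x)}r, \tag{6}$$

for both types.

Under $\nu$, given the degree $k$, the letters are i.i.d. with probabilities proportional to $(r,S,r)$, conditioned to have sum 0 or 1. Put $c_+=S+2r$ and $\theta=2r/c_+$. The conditioning has probability asymptotic to a constant times $k^{-1/2}$, so

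$$\nu(k):=\nu(\text{degree}=k)\sim Cq_kc_+^kk^{-1/2}. \tag{7}$$

After normalization, $\nu(k)$ is what we call the degree law of a typical face. By Hoeffding's inequality, with $\nu$-conditional probability tending to one, the first $tk$ letters contain $\theta tk/2+o(k)$ letters of each sign and $(1-\theta)tk+o(k)$ zeros, uniformly in $t$. Note that $(1-\theta)y=\theta/2$.

### 4.2 An exact variance identity

**Lemma 6.** *We have*
$$\mathbb E\,\xi(\xi-1)=\nu\big(d(d-1)+2y\,dl+y^2l(l-1)\big)=6\,\mathbb E\,\mathsf v. \tag{8}$$
*In particular, $\mathbb E\xi^2<\infty$ if and only if $\nu(k^2)<\infty$.*

*Proof.* The first equality counts ordered pairs of distinct down sides by their last common cell.

Put $A_i=\sum_kq_k(k-1)(k-2)\mathsf M_{k-3}(i)=A_{-i}$. Removing two marked letters shows that the three terms in (8) equal $r(A_1+A_2)$, $2r(A_0+A_1)$ and $r(A_0+A_1)$. Their sum is $r(3A_0+4A_1+A_2)$.

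To compute $\mathbb E\mathsf v$, give each side or chord the average label of its endpoints. For both types of word, the label of letter $i$ minus that of the edge through which the cell is entered is

$$D_i=\frac12\Big(\sum_{j<i}x_j-\sum_{j>i}x_j\Big).$$

The bridge value at a down side other than the root is the sum of these increments along the chain of cells leading to it. For chains of a fixed length, the expected counting measure is a product, over the cells, of finite measures on words with a marked letter. Reversing one word preserves its measure and changes the sign of its increment. So second moments add:

$$\mathbb E\mathsf v=\nu\Big(\sum_iD_i^2\big(\mathbf 1_{x_i=-1}+y\mathbf 1_{x_i=0}\big)\Big).$$

Remove letter $i$, leaving a sequence $x'$ of length $j=k-2$. Its weight in this sum is $q_k\omega(x')$. Its total $s$ lies in $\{1,2\}$ if $x_i=-1$, and in $\{0,1\}$ if $x_i=0$.

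The sum of $D_i^2$ over the $j+1$ places where the letter can be reinserted is

$$\frac14\sum_{e,f\le j}x'_ex'_f\,(j+1-2|e-f|).$$

Suppose that $x'$ has $n_+$ letters $+1$ and $n_-$ letters $-1$, so that $s=n_+-n_-$. Averaging over permutations of $x'$ gives

$$\frac{j+1}{12}\big(2(n_++n_-)+s^2\big)=\frac{k-1}{12}\big((2+s)n_++(2-s)n_-\big).$$

Sequences with total $s$ thus contribute $\frac r{12}\big((2+s)A_{s-1}+(2-s)A_{s+1}\big)$. Adding the cases $s=0,1,2$ with multiplicities $1,2,1$ gives $\frac r6(3A_0+4A_1+A_2)$. ∎

### 4.3 Large merged faces

Let $e(u)=e^{-u}-1+u$. The ratio $e(u)/u$ increases and $e(u)/u^2$ decreases. Hence

$$e(cu)/e(u)\ \text{ lies between }c\text{ and }c^2\qquad(c,u>0). \tag{9}$$

**Lemma 7.** *Suppose that $\mathbb E\xi^2=\infty$. Then, as $\lambda\downarrow0$ with δ fixed,*
$$\mathbb E\,e(\lambda\xi)\sim\nu\big(e(\lambda\theta k)\big),\qquad \mathbb E\big[e(\lambda\xi);\ \text{not δ-regular}\big]=o\big(\mathbb E\,e(\lambda\xi)\big).$$

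*Proof.* Define $\varepsilon$ by $\mathbb Ee^{-\lambda Y}=e^{-\lambda y+\varepsilon}$. Then $0\le\varepsilon=o(\lambda)$ and $\varepsilon=\mathbb Ee(\lambda Y)+O(\lambda^2)$. Put $J=d+yl$. Conditioning on the first word gives

$$\mathbb Ee(\lambda Y)=P_0\big(e(\lambda J-\varepsilon l)\big)+a\varepsilon,\qquad \mathbb Ee(\lambda\xi)=P_1\big(e(\lambda J-\varepsilon l)\big)+\frac{Sb}r\varepsilon .$$

Since $1-a=b$, these identities and (6) yield

$$\mathbb Ee(\lambda\xi)=\nu\big(e(\lambda J-\varepsilon l)\big)+O(\lambda^2).$$

Now $\varepsilon l=o(\lambda J)$ uniformly. The ratio $J/k$ is bounded, and given $k\to\infty$ it tends to $\theta$ in probability. Bounded degrees contribute $O(\lambda^2)$, whereas $\mathbb Ee(\lambda\xi)/\lambda^2\to\infty$. With (9), this proves the first assertion.

For the second, consider the expected counting measure of pairs consisting of a dissection and one of its cells. Condition on the word of that cell. By the branching property, the branches behind its zeros are i.i.d. The part on the root side of the cell is finite, and its law depends only on the type of the word.

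As the degree $k$ tends to infinity, the first $tk$ letters account for $\theta tk+o(k)$ sides of the cell itself. By the law of large numbers, their branches account for $2y(1-\theta)tk+o(k)=\theta tk+o(k)$ other sides. Both estimates hold in probability, uniformly in $t$.

So, for fixed $\eta>0$, the cell is δ-dominant and $\xi\ge(1-\eta)\theta k$ with conditional probability $\chi_k\to1$. A dissection has at most one δ-dominant cell. Therefore

$$\begin{aligned}\mathbb E[e(\lambda\xi);\ \text{δ-regular}]&\ge\sum_k\nu(k)\chi_k\,e\big(\lambda(1-\eta)\theta k\big)\\&\ge\big((1-\eta)^2-o(1)\big)\mathbb Ee(\lambda\xi).\end{aligned}$$

Let $\eta\to0$. ∎

### 4.4 Equivalent forms of (H)

Put $\Phi(u)=\mathbb E(1-u)^\xi-(1-u)$. The equation for $R_t$ reads

$$\Phi(1-R_t/R)=(1-t)/R,\qquad\text{so}\qquad \Phi(1/B_n)=1/(Rn). \tag{10}$$

**Lemma 8.** *The sequence $\mathbf q$ is critical if and only if $\mathbb E\xi=1$. For $\alpha\in(1,2]$, the following are equivalent.*

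1. *Condition (H).*
2. *$\Phi$ is regularly varying at 0 with index $\alpha$.*
3. *$\mathbf q$ is critical, and the normalized law $\nu(k)$ is in the α-stable domain of attraction. For $\alpha=2$ this includes all laws of finite variance.*

*If $w(|V|>n)\sim Cn^{-1-1/\alpha}$, then $B_n\sim C'n^{1/\alpha}$ for some $C'>0$.*

*Proof.* The root edge of a pointed map goes towards $v_*$, goes away from it, or is level. In the last case it separates two branches. This gives the classical formula [BDG]

$$Q(t):=\sum_{(\mathfrak m,v_*)}w(\mathfrak m)t^{|V|-1}=2(R_t-t)+S(R_t)^2 .$$

The left derivative $S'(R)=S\,\mathbb EY/R$ is finite.

If $\mathbb E\xi<1$, then $\Phi$ is asymptotically linear and $Q'(1)<\infty$. So $\mathbf q$ is not critical and all three conditions fail.

If $\mathbb E\xi=1$, then (10) gives $(R-R_t)/(1-t)\to\infty$, and

$$Q(1)-Q(t)\sim2(1+S/r)(R-R_t).$$

In particular $\mathbf q$ is critical. By summation by parts and Karamata's Tauberian theorem, (H) is equivalent to regular variation of $Q(1)-Q(1-u)$ with index $1/\alpha$. Inverting (10) proves that 1 and 2 are equivalent, and also gives the last assertion.

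A nonnegative variable $V$ of finite positive mean is in the α-stable domain of attraction if and only if $\mathbb Ee(\lambda V)$ is regularly varying at 0 with index $\alpha$ [BGT, Theorem 8.1.6]. We have $\Phi(1-e^{-\lambda})=\mathbb Ee(\lambda\xi)-e(\lambda)$. The equivalence of 2 and 3 now follows from Lemma 6 when the variance is finite, and from Lemma 7 when it is infinite. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Let $\mathbb P_n$ be the law of the decorated Galton–Watson tree conditioned to have $n$ leaves. It satisfies (U).

**Removing the conditioning.** Following [K, §6], take an i.i.d. sequence of nodes and cut it after each leaf. The resulting *blocks* are i.i.d. Let $\eta_j\ge-1$ be the sum of $\xi-1$ over block $j$.

Within a block, the walk decreases only at the last step. So $n$ blocks code a tree exactly when the partial sums of the $\eta_j$ first hit $-1$ at time $n$. By the cyclic lemma, the multiset of nodes under $\mathbb P_n$ has the law of the multiset in $n$ blocks conditioned on $\eta_1+\dots+\eta_n=-1$.

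Summing over the length of a block gives

$$\mathbb E(1-u)^{\eta_1}=\frac1{1-R\,\Phi(u)}.$$

By (10) and Lemma 8, the Laplace transform of $(\eta_1+\dots+\eta_n)/B_n$ tends to $e^{\lambda^\alpha}$. The limit law has a bounded density that is positive at 0. Gnedenko's lattice local limit theorem then gives, for the $n$ under consideration and $n'\in\{\lfloor n/2\rfloor,\lceil n/2\rceil\}$,

$$\sup_j\frac{\mathbb P(\eta_1+\dots+\eta_{n'}=j)}{\mathbb P(\eta_1+\dots+\eta_n=-1)}\le C. \tag{11}$$

Thus each half of the conditioned sequence of blocks has bounded density with respect to the i.i.d. law. For sums over the nodes of a half, this transfers tightness, and convergence to a constant in probability or in $L^1$. We then add the two halves.

**The root edge.** A block has on average $R$ nodes and finitely many chords. So $N/n\to R$ in probability and $\Lambda/n$ converges to a constant in $L^1$. Since $N\ge n-1$, the ratio $1+\Lambda/N$ converges to a positive constant in $L^1$.

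As an unrooted pointed map, $M_n$ has density proportional to $1+\Lambda/N$ with respect to the law induced by $\mathbb P_n$. Indeed, it can be rooted at any of $2(N+\Lambda)$ oriented edges instead of $N$. The two laws are therefore within $o(1)$ in total variation.

**Finite variance.** By (10), $B_n^2\sim Rn\,\mathbb E\xi(\xi-1)/2$. The law of large numbers, Lemma 6 and (11) give $\sigma^2/B_n^2\to2$, $\mathcal V/\sigma^2\to1/6$ and $\Delta/\sigma\to0$. Proposition 5(a) applies.

**Infinite variance.** Now $n=o(B_n^2)$ and $\mathbb Ee(\xi/B_n)\sim1/(Rn)$. Since $\min(u^2,1)\le3e(u)$, Markov's inequality and (11) show that $\sigma/B_n$ is tight. In the same way, Lemma 7 gives, for every δ,

$$\sum_{v\text{ not δ-regular}}\min(m_v^2/B_n^2,\,1)\to0\quad\text{in probability.} \tag{12}$$

By (10), a sum of $\lfloor Rn\rfloor$ independent copies of $(\xi-1)/B_n$ converges to the law with Laplace transform $e^{\lambda^\alpha}$.

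Suppose that $\alpha=2$. This limit is Gaussian with variance 2. So the largest summand tends to zero, and by Raikov's theorem [GK, §28] the sum of the squared summands tends to 2. Applying this to each half and using (11), we get $\Delta/B_n\to0$ and $\sigma^2/B_n^2\to2$.

Nodes of bounded degree contribute $O_{\mathbb P}(n)=o_{\mathbb P}(B_n^2)$ to $\sigma^2$ and to $\mathcal V$. Irregular nodes are negligible by (12). For the remaining nodes, $\mathsf v/m^2$ is arbitrarily close to $1/6$ by Lemma 4(ii). Hence $\mathcal V/\sigma^2\to1/6$, and Proposition 5(a) applies.

Suppose that $\alpha<2$. Kortchemski's theorem [K, Theorem 6.1] covers critical aperiodic offspring laws in the α-stable domain of attraction. With the normalization above, it states that $W_{\lfloor Nt\rfloor}/B_n\to X$ for the tree conditioned on $n$ leaves.

To check aperiodicity, choose $k\ge3$ with $q_k>0$, and a possible value $y_0\ge1$ of $Y$. The root word $(1,0,\dots,0)$ shows that $\xi$ can equal $1+(k-2)y_0$. Replace one of its branches by the all-zero word of degree $k$, followed by $k-1$ branches of size $y_0$. This gives the value $1+2(k-2)y_0$, which is coprime to the first.

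Together with (12), this verifies the hypotheses of Proposition 5(b). Theorem 1 is proved. ∎

*Proof of Corollary 2.* By [BCM, Theorem 1.1], each of the two critical percolation clusters, given that it has an edge, is a Boltzmann map. Its weights are admissible and critical, and satisfy $q_k\sim CA^kk^{-5/3}$ for some $C,A>0$. In particular odd degrees occur.

It is also shown in [BCM, §§1 and 5] that these weights are non-regular critical, so the face degree has no exponential moment. Since $\nu$ is finite, (7) forces $Ac_+=1$. Hence $\nu(k)\sim Ck^{-13/6}$. By Lemmas 7 and 8, (H) holds with $\alpha=7/6$, and $B_n\sim C'n^{6/7}$.

Albenque and Ménard [AM] prove that the root spin cluster is a Boltzmann map, with $q_3>0$. By their Theorem 1.3, $\mathbb P(|V|>n)$ is asymptotic to a constant times $n^{-13/7}$, $n^{-17/11}$ or $n^{-3/2}$, according as $g<g_c$, $g=g_c$ or $g>g_c$. This gives admissibility, and (H) with $\alpha=7/6$, $11/6$ or $2$.

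In every case Theorem 1 applies. ∎

## 6. Proof of Theorem 3

### 6.1 The constant

For $z>0$, let $\rho_k^z$ be the probability measure on words of degree $k$ proportional to $z^{l(x)}$. Put $h=l-\mathbf 1_{\text{type }0}$.

For fixed $k$, the type is determined by the parity of $l$. So $h$ is a nondecreasing function of $l$, and it is nonconstant if $k\ge3$. Therefore $\sum p_k\rho_k^z(h)$ is continuous and strictly increasing in $z$. Its limits at $0$ and $\infty$ are $-\sum_{k\text{ odd}}p_k<0$ and $\sum(k-2)p_k>0$. Let $z$ be its unique zero, and set

$$\pi=\sum_kp_k\rho^z_k,\qquad\gamma=\pi\Big(d(d-1)+\frac{2dl}z+\frac{l(l-1)}{z^2}\Big). \tag{13}$$

For triangulations, $z=\sqrt3-1$ and $\gamma=3/2$. This recovers the factor $(6/n)^{1/4}$ of [LG].

Removing a marked letter, and using the symmetry $x\mapsto-x$, gives $\pi(l)=z\pi(d)$. By the choice of $z$, this also equals $\pi(\text{type }0)$. Since $k=2d+l+\mathbf 1_{\text{type }0}$, we get $\pi(d)-\pi(\text{type }1)=\bar k/2-1>0$, where $\bar k=\sum kp_k$.

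Define

$$R=\frac{\pi(d)}{\bar k/2-1},\qquad r=\sqrt R,\qquad S=zr,$$

and choose $q_k$ so that $q_k\omega(x)/r=\pi(x)/\pi(d)$. The measures $P_0$ and $P_1$ of §4.1 then have masses $1$ and $1-1/R$. Also $a+b=\nu(d)=1$ and $b>0$. So branches are subcritical and $\mathbb E\xi=1$. Lemma 6 applies to this random node and gives

$$\mathbb E\xi(\xi-1)=6\,\mathbb E\mathsf v=\gamma/\pi(d). \tag{14}$$

For large $n$, the same construction applies to the frequencies $n_k/n$. We mark the resulting objects with $(n)$. By monotonicity, $z^{(n)}\to z$.

### 6.2 Word frequencies

Consider a uniform pointed map with the given face degrees whose root edge goes towards $v_*$. It satisfies (U). Its numbers of edges $E=N+\Lambda$ and of vertices $V=E-n+2$ are fixed. Let $f_x$ be the number of cells with word $x$.

**Claim.** *For each word $x$, $f_x/n\to\pi(x)$ in probability.*

The counts must have the prescribed degree totals and satisfy $\sum f_xh(x)=0$. Then $\Lambda$ is both the number of zeros and the number of type 0 cells. Let $\Lambda_1$ be the number of zeros in type 1 cells.

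Make the cells distinguishable. By the cyclic lemma, there are $\Lambda_1(\Lambda-1)!$ ways to match zeros with type 0 cells without creating a cycle. Each matching gives $N!/(V-1)!$ trees. So the number of maps with counts $(f_x)$ is

$$\frac{\Lambda_1}{\Lambda(N+1)}\cdot\frac{(N+1)!}{(V-1)!\prod_{\text{type }1}f_x!}\cdot\frac{\Lambda!}{\prod_{\text{type }0}f_x!}.$$

On the other hand, the product

$$(R^{(n)})^{-(V-1)}\prod_{\text{type }1}P_1^{(n)}(x)^{f_x}\prod_{\text{type }0}P_0^{(n)}(x)^{f_x}=\frac1{R^{(n)}}\prod_k(q_k^{(n)})^{n_k}$$

does not depend on the counts. Hence the probability of $(f_x)$ is proportional to

$$\frac{\Lambda_1}{\Lambda(N+1)}\,\Pi_1\Pi_0. \tag{15}$$

Here $\Pi_1$ is the probability that $N+1$ independent nodes give $V-1$ leaves and the prescribed counts of root words. Similarly, $\Pi_0$ is the probability that $\Lambda$ samples from $P_0^{(n)}$ give the prescribed type 0 counts.

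We first show that some admissible vector of counts gives (15) the value $e^{-o(n)}$. Fix a large $K$ and put $\varepsilon_K=\sum_{k>K}kp_k+e^{-K}$.

- For degrees $k\le K$, round the numbers $n\pi^{(n)}(x)$, keeping the degree totals.
- Give each face of degree $k>K$ a word without zeros. Such a word has probability at least $(n_k/n)C^{-k}$. Since $n_k\log(n/n_k)\le kn_k+ne^{-k}$, these faces cost a factor $e^{-O(\varepsilon_Kn)}$.
- The sum $\sum f_xh(x)$ is now $O(\varepsilon_Kn)$. It is even, because $h\equiv k\pmod2$. Fix $k_0\ge3$ with $p_{k_0}>0$. Switching a face of degree $k_0$ between a word with $k_0-3$ zeros and one with $k_0-2$ zeros changes the sum by 2. So $O(\varepsilon_Kn)$ switches make it zero.

By Stirling's formula, (15) is then at least $e^{-O(\varepsilon_Kn)}$ for large $n$. Letting $K\to\infty$ gives the lower bound.

There are at most $n$ possible values of $\Lambda$, and each determines $N$. We have $V-1\sim n\pi(d)/R$ and $V-1\le N+1\le E+1$. By Hoeffding's inequality for the number of leaves, the total of (15) over counts with $|N/n-\pi(d)|>\varepsilon$ is exponentially small. Thus $N/n\to\pi(d)$ and $\Lambda/n\to\pi(\text{type }0)$. Applying Hoeffding's inequality once more, to the frequency of a fixed word, proves the claim.

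The second moment hypothesis makes $k^2$ uniformly integrable. So the claim extends to empirical averages of any function of words that is $O(k^2)$.

### 6.3 Merged faces

Condition on the counts. Passing to subsequences, we may treat them as deterministic and convergent. The matching of zeros with type 0 cells is uniform, conditioned to have no cycle. This event has probability $\Lambda_1/\Lambda\to b>0$. It is therefore enough to prove convergence in probability under the unconditioned matching. There we call the components of the type 1 cells the merged faces. Each of them is a finite tree.

Exploring one or two such components for a bounded number of steps reveals asymptotically independent words of law $P_0$. By first and second moments, the number of merged faces of any fixed shape, divided by $N$, converges to the probability of that shape for the random node of §6.1.

It remains to control large shapes. We count ordered pairs of down sides by their last common cell. Write $\sum_0$ for a sum over type 0 cells, so that $\sum_0l/\Lambda\to a<1$ and $\sum_0d/\Lambda\to P_0(d)$.

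By Maclaurin's inequality, the expected product of $j$ nonnegative numbers sampled without replacement is at most the $j$-th power of their mean. Summing over chains of distinct cells, the expected number of down sides behind a given zero is therefore at most

$$\frac{\sum_0d}{\Lambda}\sum_{j\ge0}\Big(\frac{\sum_0l}{\Lambda-1}\Big)^j\longrightarrow\frac{P_0(d)}{1-a}=\frac1z .$$

For two given zeros, the expected number of pairs of down sides reached through disjoint chains is at most

$$\frac{(\sum_0d)^2}{\Lambda(\Lambda-1)}\sum_{i,j\ge0}\Big(\frac{\sum_0l}{\Lambda-2}\Big)^{i+j}\longrightarrow\frac1{z^2}.$$

Summing over the possible last common cells gives $\limsup\mathbb E\sigma^2/n\le\gamma$.

By (14) and the convergence of shape frequencies, a large finite set of shapes already contributes nearly $\gamma$ to $\sigma^2/n$. So the expected contribution of all other shapes is arbitrarily small. Since $\mathsf v\le Cm(m-1)$, we conclude that, in probability,

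$$\sigma^2/n\to\gamma,\qquad\mathcal V/n\to\gamma/6,\qquad\Delta^2/n\to0 .$$

Finally, $1+\Lambda/N$ is bounded and converges to a constant. As in §5, the restriction on the root edge changes the law of the unrooted pointed map by $o(1)$ in total variation. Proposition 5(a), with $B_n=\sqrt{\gamma n/2}$, proves Theorem 3. ∎
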